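\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\ol}{\overline}
\newcommand{\ep}{\varepsilon}
\newcommand{\ph}{\varphi}

\begin{document}
\title{Testing the plurisubharmonicity of non-archimedean metrics on curves}
\author{Claude}
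\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that an upper semicontinuous non-archimedean metric on an ample line bundle is a decreasing limit of Fubini--Study metrics if and only if it is subharmonic along curves. The ground field and the singularities of the variety are arbitrary. Over a non-trivially valued field, the semipositivity of a continuous metric can be tested on the closed curves of the variety itself.
\end{abstract}

\tableofcontents

\section*{Introduction}

Let $K$ be a field which is complete for a non-archimedean absolute value, possibly the trivial one. Let $X$ be a projective $K$-scheme with Berkovich space $X^{\an}$, and let $L$ be an ample line bundle on $X$. We write metrics additively. Thus a {\it metric} $\ph$ on $L$ attaches to each frame $e$ of $L$ on a Zariski open set $U$ a function $\ph-\log|e|:U^{\an}\to\R\cup\{-\infty\}$, and this function changes by $-\log|u|$ when $e$ is multiplied by a unit $u$. We call $\ph$ {\it usc} (resp. {\it continuous}) if these functions are upper semicontinuous (resp. real-valued and continuous). A {\it Fubini--Study metric} is a metric of the form
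$$ \frac1m\max_i\,(\log|s_i|+c_i), $$
where the $s_i$ are finitely many sections of $L^m$ without common zero and $c_i\in\R$. A metric is {\it plurisubharmonic} ({\it psh}) if it is the pointwise limit of a decreasing net of Fubini--Study metrics. This is the notion on which global non-archimedean pluripotential theory rests (\cite{BFJ1}, \cite{BE}, \cite{BJ}). If $K$ is non-trivially valued, the continuous psh metrics are the semipositive metrics of Zhang \cite{Zh}; see \cite[\S7]{BE}.

The definition asks for global sections, whereas plurisubharmonicity in complex analysis is a local condition which is checked on curves. On Berkovich curves there is a local theory of subharmonic functions, due to Thuillier \cite{Th}, so the complex definition also makes sense here. By a {\it test curve} we mean a $K'$-morphism $\gamma:C\to X_{K'}$, where $K'$ is an algebraically closed, non-trivially valued, complete extension of $K$ and $C$ is a smooth projective connected curve over $K'$. We say that a usc metric $\ph$ is {\it subharmonic along curves} if $\gamma^*\ph-\log|e|$ is subharmonic for every test curve $\gamma$ and every local frame $e$ of $\gamma^*L$. Gubler and Rabinoff \cite{GR} take the analogous condition for analytic curves as the definition of a `classically psh' function. The problem is whether the local and the global notion agree. Our first main theorem says that they always do.

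\begin{thm}\label{main1}
For a usc metric $\ph$ on $L$, the following conditions are equivalent$:$
\begin{enumerate}
\item[(1)] $\ph$ is psh.
\item[(2)] $\ph$ is subharmonic along curves.
\end{enumerate}
\end{thm}

Fubini--Study metrics are subharmonic along curves, and this property passes to decreasing limits. So the content of the theorem is that (2) implies (1). It follows that plurisubharmonicity is local on $X^{\an}$, is inherited by usc pointwise limits and descends along surjective morphisms (Corollary \ref{cor}).

Over $\mathbb{C}$, the corresponding statement is obtained by combining Demailly's regularization \cite{De} with theorems of Forn\ae ss--Narasimhan \cite{FN} and Coman--Guedj--Zeriahi \cite{CGZ}. In the non-archimedean case, dimension one belongs to Thuillier's theory, and Gubler--Martin \cite{GM} showed that the semipositivity of a {\it model} metric can be tested on curves. Boucksom--Favre--Jonsson \cite{BFJ1} proved a regularization theorem on smooth varieties over discretely valued fields of residue characteristic zero, but its hypothesis is itself global. We know of no earlier proof of Theorem \ref{main1} for general metrics in dimension at least two.

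The proof has three steps, in which we construct sections that are large at a divisorial point, at a smooth point and at a singular point. The first step combines an orthogonality estimate of the kind used in \cite{BDPP}, \cite{BFJ2} with a quantitative form of the domination principle of Bedford--Taylor \cite{BT}, which we prove on generic complete intersection curves. In the second step we differentiate sections, a device known from \cite{EKL}, and bound the derivatives by Cauchy's inequality. The third step is an induction on the singular locus, modelled on the complex theory in \cite{FN} and on Rossi's local maximum principle \cite{Ro}. We use neither resolution of singularities, nor multiplier ideals, nor the continuity of envelopes.

For usc metrics one cannot dispense with the extensions $K'$, since curves defined over $K$ do not pass through every point of $X^{\an}$. The second main theorem removes them for continuous metrics.

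\begin{thm}\label{main2}
Assume that $K$ is non-trivially valued. For a continuous metric $\ph$ on $L$, the following conditions are equivalent$:$
\begin{enumerate}
\item[(1)] $\ph$ is semipositive.
\item[(2)] The restriction of $\ph$ to every integral closed curve in $X$ is semipositive.
\end{enumerate}
\end{thm}

Again only the passage from (2) to (1) needs proof. We express subharmonicity by an inequality whose failure is an open condition in families of curves, and then apply Theorem \ref{main1}.

\section*{Convention}

We write $K^\circ$ for the valuation ring of $K$ and $k$ for its residue field. For a complete extension $K'/K$, the projection $X_{K'}^{\an}\to X^{\an}$ is denoted by $\pr$. We often omit pull-backs from the notation. Psh metrics and subharmonic functions are allowed to be identically $-\infty$ on components. For a continuous metric $f$ on $L$ and $s\in H^0(X,L^m)$, we put $\|s\|_f:=\sup_{X^{\an}}\exp(\log|s|-mf)$.

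Both theorems are unchanged when $(L,\ph)$ is replaced by $(L^a,a\ph)$ with $a\geq1$. A Fubini--Study metric on a closed subscheme extends to one on $X$: lift high powers of its sections, and take the maximum with a sufficiently negative Fubini--Study metric.

By {\it Dini's lemma} we mean the following consequence of compactness. If a decreasing net of usc functions on a compact space has a negative limit at every point, then its members are eventually negative everywhere. We refer to \cite{Be} for Berkovich spaces and to \cite[\S\S4--6]{BE} for models and model metrics.

\section{Proof of the first main theorem}

We begin by turning Theorem \ref{main1} into a pointwise statement. For a continuous metric $f$ on $L$, let $Q(f)$ be the supremum of the Fubini--Study metrics $\psi\leq f$. It is lower semicontinuous, it is increasing in $f$, and $Q(f+c)=Q(f)+c$ for $c\in\R$. Moreover
\begin{equation}\label{Q}
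Q(f)=\sup\Big\{\frac1m\big(\log|s|-\log\|s\|_f\big)\ \Big|\ m\geq1,\ s\in H^0(X,L^m),\ \|s\|_f>0\Big\}.
\end{equation}

\begin{lem}\label{env}
A usc metric $\ph$ is psh if and only if $\ph\leq Q(f)$ for every continuous metric $f$ with $\ph<f$.
\end{lem}

\begin{proof}
The necessity follows from Dini's lemma. Conversely, let $f>\ph$ be continuous and choose $\ep>0$ with $\ph<f-2\ep$. For each point $x$ there is a Fubini--Study metric $\psi_x\leq f-2\ep$ such that $\ph<\psi_x+\ep$ at $x$, hence near $x$. The maximum of finitely many $\psi_x+\ep$ is then a Fubini--Study metric $\psi$ with $\ph<\psi<f$. Hence the Fubini--Study metrics $>\ph$ form a downward directed set, and its infimum is $\ph$.
\end{proof}

\begin{lem}\label{base}
For a complete extension $K'/K$, we have $Q(\pr^*f)\leq\pr^*Q(f)$.
\end{lem}

\begin{proof}
Take $s\in H^0(X,L^m)\otimes_KK'$ with $c:=\|s\|_{\pr^*f}>0$. For $y\in X^{\an}$, let $N_j(y)$ be the tensor norm of $s^j(y)\in L^{mj}(y)\otimes_KK'$, where the fibre $L^{mj}(y)$ is normed by $f$. For any $\beta\in(0,1)$ we can write $s^j=\sum_is_i\otimes b_i$ with $b_i\in K'$ $\beta$-orthogonal over $K$, and then
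$$ \beta\max_i|s_i(y)|_f|b_i|\leq N_j(y)\leq\max_i|s_i(y)|_f|b_i|. $$
In particular $N_j$ is continuous. As $j$ runs through the powers of $2$, $N_j(y)^{1/j}$ decreases to a spectral radius, which is the maximum of $|s|_f$ on $\pr^{-1}(y)$ by \cite[1.3.1]{Be}. Given $\ep>0$, Dini's lemma therefore provides $j$ with $2N_j\leq(ce^{\ep})^j$ everywhere. Taking $\beta=1/2$, we get $\|s_i\|_f|b_i|\leq(ce^\ep)^j$ for all $i$. Since $|s|^j\leq\max_i|s_i||b_i|$, formula \eqref{Q} gives $m^{-1}(\log|s|-\log c)\leq\pr^*Q(f)+\ep$.
\end{proof}

Condition (2) of Theorem \ref{main1} is preserved by extension of the ground field and by restriction to closed subschemes, and $Q(f)$ depends only on $X_{\mathrm{red}}$. By the two lemmas, {\it we may assume until the end of the proof of Theorem \ref{main1} that $K$ is algebraically closed and non-trivially valued and that $X$ is reduced.}

Next we recall the potential theory of a smooth projective connected curve $C$ over such a field (\cite[Chapters 2, 3]{Th}; see also \cite{BPR}). A usc function $u$ on an open set $U\subseteq C^{\an}$ is subharmonic if the following holds for every strictly affinoid domain $D\subseteq U$: a harmonic function on $D$ which majorizes $u$ on the finite Shilov boundary $\partial D$ majorizes $u$ on $D$.
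\begin{enumerate}
\item[(C1)] Subharmonicity is local, and is preserved by finite maxima, by linear combinations with positive coefficients and by decreasing limits. Harmonic functions and the functions $\log|g|$ with $g$ analytic are subharmonic. A subharmonic function on a connected open set which attains its supremum is constant.
\item[(C2)] Let $p:C'\to C$ be finite and surjective. Then $p^{-1}(D)$ is strictly affinoid with boundary $p^{-1}(\partial D)$, and harmonic functions pull back to harmonic functions. Hence a usc function $u$ is subharmonic if $p^*u$ is.
\end{enumerate}
We only use strictly semistable models $\cC$ of $C$ whose special fibre has at least two components. The components correspond to a finite set $V\subseteq C^{\an}$, the set of vertices of the skeleton. A function $u:V\to\R$ has a unique continuous extension $u_V$ to $C^{\an}$ which is harmonic off $V$. We put
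$$ \Delta u(v):=\sum_{e=[v,v']}\frac{u(v')-u(v)}{\mathrm{length}(e)}, $$
the sum being over the edges at $v$. The operator $\Delta$ is symmetric, and $\sum_v\Delta u(v)=0$.

By a {\it system of level $m$} we mean a finite family $\bs=(s_0,\dots,s_N)$ of sections of $L^m$ without common zero. We put $\psi_{\bs}:=m^{-1}\max_i\log|s_i|$. On a curve, $\bs$ defines a morphism $\cC\to\P^N_{K^\circ}$ for every sufficiently fine model $\cC$. The curvature $\mu_{\bs}$ of $\psi_{\bs}$ is the measure on $V$ whose mass at $v$ is $m^{-1}$ times the degree of $\cO(1)$ on the corresponding component. It does not depend on the model.
\begin{enumerate}
\item[(C3)] The metric $\psi_{\bs}+u_V$ is harmonic off $V$. It is harmonic (resp. subharmonic) near $v\in V$ if $\mu_{\bs}(v)+\Delta u(v)$ is zero (resp. non-negative). If $\cC$ is also fine enough for a system $\bs'$, then $\mu_{\bs'}-\mu_{\bs}=\Delta(\psi_{\bs'}-\psi_{\bs})$.
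\end{enumerate}

\begin{lem}\label{curve}
Let $\ph$ be a subharmonic metric on a line bundle on $C$, let $\bs,\bs'$ be systems for this bundle and let $a\in\R$. Put $u:=\max(\ph-\psi_{\bs}-a,0)$. Then
$$ \int u\,d\mu_{\bs'}\leq\big(\sup u+2\sup|\psi_{\bs'}-\psi_{\bs}|\big)\,\mu_{\bs}(\{u>0\}). $$
\end{lem}

\begin{proof}
Fix a model which is fine enough for both systems. We first show that $\mu_{\bs}+\Delta u\geq0$ on $V$. If this fails at $v$, then by lowering the value at $v$ we get a function $u'$ on $V$ with $\mu_{\bs}(v)+\Delta u'(v)=0$. Let $\Omega$ be the connected component of $C^{\an}\setminus(V\setminus\{v\})$ containing $v$. Since $\psi_{\bs}+u$ is subharmonic, $u-u'_V$ is subharmonic on $\Omega$ by (C3). It is usc on the compact set $\ol\Omega$, zero on the non-empty boundary and positive at $v$. So it attains its maximum in $\Omega$ and is a positive constant there. This contradicts upper semicontinuity at the boundary.

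At a vertex where $u=0$ we have $\Delta u\geq0$, because $u\geq 0$. Hence the negative part of $\Delta u$ has mass at most $\mu_{\bs}(\{u>0\})$, and the positive part has the same mass as the negative part. The lemma now follows from
$$ \int u\,d\mu_{\bs'}=\int u\,d\mu_{\bs}+\sum_{v\in V}(\psi_{\bs'}-\psi_{\bs})(v)\,\Delta u(v). \qedhere $$
\end{proof}

We transport this inequality to higher dimension by cutting with generic sections. Let $X$ be integral of dimension $n\geq1$ and let $\bs^1,\dots,\bs^n$ be systems of levels $m_1,\dots,m_n$. Give the field $K(t)$ of rational functions in variables $t_{ji}$ the Gauss norm, and embed it isometrically in a complete algebraically closed field $K'$. The divisors of the sections $\sigma_j:=\sum_it_{ji}s^j_i$ meet properly on $X_{K'}$. Regarding their intersection cycle as a measure, we define
$$ \mu(\bs^1,\dots,\bs^n):=\frac{1}{m_1\cdots m_n}\,\pr_*(\dv\sigma_1\cdots\dv\sigma_n). $$
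This is a positive measure on $X^{\an}$ with finite support and total mass $(L^n)$. It is independent of $K'$ and symmetric in the systems.

\begin{lem}\label{slice}
\begin{enumerate}
\item[(1)] Given $\bs^2,\dots,\bs^n$, there are finitely many test curves $\gamma_l$ and numbers $a_l>0$ such that, for every system $\bs$,
$$ \mu(\bs,\bs^2,\dots,\bs^n)=\sum_la_l\,(\pr\circ\gamma_l)_*\mu_{\gamma_l^*\bs}. $$
\item[(2)] Let $\bs=(s_0,\dots,s_N)$ be a system of level $m$ and let $v\in X^{\an}$. Let $Y\subseteq\P^N_k$ be the Zariski closure of the reduction of the point $(s_0(v):\dots:s_N(v))$. If $\dim Y=n$, then $\mu(\bs,\dots,\bs)(\{v\})\geq m^{-n}\deg Y$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $K_1\subseteq K'$ be the completed algebraic closure of the field generated over $K$ by the $t_{ji}$ with $j\geq2$. We take for $\gamma_l$ the normalizations of the components of the cycle $\dv\sigma_2\cdots\dv\sigma_n$ on $X_{K_1}$, and for $a_l$ their multiplicities divided by $m_2\cdots m_n$. By the projection formula, it remains to check on a smooth curve over $K_1$ that $\pr_*\dv\sigma_1=m_1\mu_{\bs}$.

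Take a model which is fine enough for $\bs$. The residues of the $t_{1i}$ are algebraically independent over the residue field $k_1$ of $K_1$, so the reduction of $\sigma_1$ has no $k_1$-rational zero. Hence exactly $m_1\mu_{\bs}(v)$ zeros of $\sigma_1$, counted with multiplicity, specialize to the component of a vertex $v$. Their specializations lie over the generic point of that component, so these zeros project to $v$.

(2) Since $\dim Y=n$, the point $v$ is an absolute value on $K(X)$. We may assume that $|s_0(v)|$ is maximal among the $|s_i(v)|$. The incidence variety $\{\sigma_1=\dots=\sigma_n=0\}$ is a vector bundle over $X$. Its function field is $E=K(X)(t_{ji}:i\geq1)$, in which $t_{j0}=-\sum_{i\geq1}t_{ji}s_i/s_0$. The intersection cycle is the cycle of $\Spec(E\otimes_{K(t)}K')$, since this scheme lies in the smooth locus of $X_{K'}$.

Extend $v$ to $E$ by the Gauss norm $w$ in the variables $t_{ji}$ $(i\geq1)$. The residue field of $w$ contains the function field of the incidence variety of $Y$. In the latter field the residues of all the $t_{ji}$ $(i\geq0)$ are algebraically independent over $k$, and they generate a subfield of index $\deg Y$. Thus $w$ induces the Gauss norm on $K(t)$, and the completion $E_w$ has degree at least $\deg Y$ over the completion $F$ of $K(t)$. Now $\Spec(E_w\otimes_FK')$ is a closed subscheme of $\Spec(E\otimes_{K(t)}K')$, and all its points project to $v$.
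\end{proof}

We also need a form of Fujita approximation, with the proof of \cite{LM}, \cite{KK}.

\begin{lem}\label{fujita}
Let $Z$ be an integral projective $k$-scheme of dimension $n$, let $H$ be a line bundle on $Z$, and let $A\subseteq\bigoplus_mH^0(Z,H^m)$ be a graded subalgebra with $A_1\neq0$. Put $d_m:=\lim_{j\to\infty}n!\,\dim((A_m)^j)/j^n$. Then $d_m\geq n!\dim A_m-o(m^n)$.
\end{lem}

\begin{proof}
A flag on $Z$ gives a valuation $\nu$ on non-zero sections, with values in $\Z^n$. It takes exactly $\dim B$ values on any subspace $B$ of $H^0(Z,H^m)$, and these values are $O(m)$ (\cite[\S1]{LM}). Fix $0\neq a\in A_1$ and put $S_m:=\nu(A_m\setminus0)-m\nu(a)$. Then $0\in S_1$ and $S_l+S_m\subseteq S_{l+m}$. For large $m$, the sets $S_m$ all generate the same group $\Lambda$. If its rank is less than $n$, then $\dim A_m=O(m^{n-1})$ and we are done.

Otherwise, normalize volumes by $\Lambda$ and let $\Sigma$ be the closure of $\bigcup_mm^{-1}\conv S_m$, a compact convex set. Counting lattice points gives $\dim A_m\leq m^n\vol\Sigma+o(m^n)$. By Khovanskii's theorem \cite{Kh}, the $j$-fold sum of $S_m$ has $j^n\vol(\conv S_m)+o(j^n)$ elements for large fixed $m$. So $d_m\geq n!\vol(\conv S_m)$. Finally, $\conv S_m\supseteq\lfloor m/l\rfloor\conv S_l$ for each $l$, and hence $m^{-n}\vol(\conv S_m)\to\vol\Sigma$.
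\end{proof}

We can now carry out the first step.

\begin{prop}\label{gauss}
Let $X$ be integral of dimension $n\geq1$, let $\ph$ be subharmonic along curves and let $f\geq\ph$ be continuous. Let $v\in X^{\an}$ be a point which is sent to the Gauss point of $\P^n$ by some system $\bs'=(s'_0,\dots,s'_n)$. Then $\ph\leq Q(f)$ at $v$.
\end{prop}

\begin{proof}
Model metrics are uniformly dense among continuous metrics, so we may assume that $f$ is a model metric. As $K$ is algebraically closed, projective models with reduced special fibre are cofinal. Replacing $L$ and the $s'_i$ by powers, we may therefore assume that $L$ is very ample and that $f$ is defined by a line bundle $\cL$ on such a model $\cX$.

The $K^\circ$-module $R_m:=H^0(\cX,\cL^m)$ is free of rank $h^0(X,L^m)$. Let $\bs_m$ be a basis of $R_m$ and put $\psi_m:=\psi_{\bs_m}$. Then $\psi_1\leq\psi_m\leq f$.

\medskip\noindent
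{\bf Claim.} The mass $\eta_m$ of $\{\psi_m<f\}$ for $\mu(\bs_m,\dots,\bs_m)$ tends to zero as $m\to\infty$ through the multiples of a suitable integer.

\begin{proof}[Proof of the claim]
Let $Z_i$ be the irreducible components of $\cX_k$, and let $v_i\in X^{\an}$ be the point which reduces to the generic point of $Z_i$. Let $A^{(i)}_m$ be the image of $R_m$ in $H^0(Z_i,\cL^m)$. Since $\cX$ is flat and $\cX_k$ is reduced, $R_m\otimes k$ injects into $\bigoplus_iA_m^{(i)}$.

We discard the indices $i$ for which $A^{(i)}$ vanishes in all positive degrees. Choose $m_0$ such that $A^{(i)}_{m_0}\neq0$ for all the other indices, and let $m$ be a multiple of $m_0$. Then $\psi_m=f$ at $v_i$. The variety $Y$ attached to $(\bs_m,v_i)$ in Lemma \ref{slice}(2) has the homogeneous coordinate ring $\bigoplus_j(A^{(i)}_m)^j$. By that lemma and Lemma \ref{fujita}, the total mass of the points $v_i$ is at least
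$$ m^{-n}n!\sum_i\dim A_m^{(i)}-o(1)\geq m^{-n}n!\,h^0(X,L^m)-o(1)=(L^n)-o(1). \qedhere $$
\end{proof}

Let $\nu_j$ be the measure $\mu(\bs',\dots,\bs',\bs_m,\dots,\bs_m)$ with $j$ copies of $\bs'$. Choose $B>0$ such that $B\geq\sup(f-\psi_m)+2\sup|\psi_{\bs'}-\psi_m|$ for all $m$, and fix $\ep>0$. The measures $\nu_j$ and $\nu_{j+1}$ differ in one argument only, so Lemma \ref{slice}(1) expresses both by the same test curves. Applying Lemma \ref{curve} with $a=j\ep$ on each of these curves, we get
$$ \ep\,\nu_{j+1}(\{\ph>\psi_m+(j+1)\ep\})\leq B\,\nu_j(\{\ph>\psi_m+j\ep\}). $$
Since $\{\ph>\psi_m\}\subseteq\{\psi_m<f\}$, it follows that
$$ \nu_n(\{\ph>\psi_m+n\ep\})\leq(B/\ep)^n\eta_m. $$
The measure $\nu_n$ is independent of $m$, and it has an atom at $v$ by Lemma \ref{slice}(2). So for a suitable $m$ we have $\ph\leq\psi_m+n\ep\leq Q(f)+n\ep$ at $v$.
\end{proof}

For the second step, let $X\subseteq\P^N$ be integral of dimension $n\geq1$ with $L=\cO(1)|_X$, and let $x\in X(K)$ be a smooth point. We choose homogeneous coordinates $s_0,\dots,s_N$ with the following properties: $x=(1:0:\dots:0)$; the sections $s_0,\dots,s_n$ have no common zero on $X$; and, with $z_l:=s_l/s_0$, the functions $z_1,\dots,z_n$ are local coordinates at $x$. For small $\rho\in|K^\times|$, these coordinates identify a neighborhood of $x$ with the closed polydisc of radius $\rho$. We denote its Gauss point by $x_\rho$.

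\begin{lem}\label{taylor}
There is an integer $e\geq1$ such that, for every continuous metric $f$ and every $\ep>0$, some constant $B>0$ has the following property. Let $F$ be a form of degree $m$ and let $\sum_\alpha c_\alpha z^\alpha$ be the Taylor expansion of $F/s_0^m$ on $X$ at $x$, in the coordinates $z_1,\dots,z_n$. Then for each $\alpha$ there is a form $F_\alpha$ of degree $m+e|\alpha|$ with
$$ F_\alpha(1,0,\dots,0)=c_\alpha,\qquad \|F_\alpha\|_f\leq B^{|\alpha|}\exp(\ep m)\,\|F\|_f. $$
\end{lem}

\begin{proof}
Take polynomials $P=(P_{n+1},\dots,P_N)$ in $z_1,\dots,z_N$ which vanish on $X$ and for which the determinant $b$ of $J:=(\partial P_j/\partial z_l)_{j,l>n}$ satisfies $b(x)=1$. For variables $T=(T_1,\dots,T_n)$ and $W=(W_{n+1},\dots,W_N)$, we have
$$ P(z+(b^2T,bW))=P(z)+bJW+b^2E(z,T,W), $$
where $E$ is a vector of polynomials in the ideal $(T)+(W)^2$.

The equation $W=-\mathrm{adj}(J)E(z,T,W)$ has a unique solution of the form $W=\sum_{|\alpha|\geq1}w_\alpha(z)T^\alpha$. Let $d$ and $c\geq1$ bound the degree in $z$ and the Gauss norm of its right hand side. By induction on $|\alpha|$, the entries of $w_\alpha$ have degree at most $d(2|\alpha|-1)$ and Gauss norm at most $c^{2|\alpha|-1}$. Hence
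$$ z+(b^2T,bW)=z+\sum_{|\alpha|\geq1}g_\alpha(z)T^\alpha, $$
where the entries $g_{l,\alpha}$ of $g_\alpha$ have degree at most $e|\alpha|$ and Gauss norm at most $B_0^{|\alpha|}$, for suitable $e$ and $B_0$.

This series is a $K(X)[[T]]$-valued point of $\{P=0\}$ which lifts the generic point of $X$. The schemes $\{P=0\}$ and $X$ coincide near that point, so the series is a point of $X$. We homogenize it by setting $\Xi_0:=s_0$ and
$$ \Xi_l(T):=s_l+\sum_{|\alpha|\geq1}s_0^{1+e|\alpha|}g_{l,\alpha}(z)\,T^\alpha\qquad(1\leq l\leq N). $$
The coefficient of $T^\alpha$ is a form of degree $1+e|\alpha|$, and $\Xi(T)$ satisfies the homogeneous equations of $X$ modulo the ideal of $X$. Define $F_\alpha$ by $F(\Xi(T))=\sum_\alpha F_\alpha T^\alpha$. At $(1,0,\dots,0)$ we have $\Xi_l(T)=T_l$ for $1\leq l\leq n$, and so $F_\alpha(1,0,\dots,0)=c_\alpha$.

To estimate $F_\alpha$, regard $f$ as a continuous function on the punctured affine cone over $X$, so that $|F|\leq\|F\|_f\exp(mf)$. Consider points $\xi,\xi'$ of the cone with coordinates in some complete extension of $K$ and with maximum norm $1$. There is $\delta\in(0,1)$, independent of the extension, such that $|\xi-\xi'|\leq\delta$ implies $|f(\xi)-f(\xi')|<\ep$. Indeed, the pairs of norm $1$ with $|f(\xi)-f(\xi')|\geq\ep$ define a compact subset of the analytification of the square of the cone, and this subset does not meet the diagonal.

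For $|T|\leq r:=\delta/B_0$, the series $\Xi(T)(\xi)$ converges to a point of the cone within distance $\delta$ of $\xi$. Cauchy's inequality gives
$$ |F_\alpha(\xi)|\,r^{|\alpha|}\leq\|F\|_f\exp(m(f(\xi)+\ep)). $$
Since $f$ is bounded on the points of norm $1$, the estimate follows.
\end{proof}

\begin{prop}\label{smooth}
Let $\ph$ be subharmonic along curves and let $f\geq\ph$ be continuous. Then $\ph\leq Q(f)$ on the analytification of the smooth locus of $X$. In particular, Theorem \ref{main1} holds when $X$ is smooth.
\end{prop}

\begin{proof}
By Lemma \ref{base}, it suffices to treat a smooth point $x\in X(K)$. Let $X_1$ be the irreducible component through $x$. Take a section $a$ of a power of $L$ which vanishes on the other components but not at $x$. For a section $s$ on $X_1$, the product $as^j$ extends by zero to $X$. Letting $j\to\infty$ in \eqref{Q}, we see that it suffices to prove the inequality on $X_1$. The case of a point is trivial, so we may place ourselves in the situation of Lemma \ref{taylor}. We may also assume that $\ph_0:=(\ph-\log|s_0|)(x)$ is finite.

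Let $K'$ be an algebraically closed complete field containing $K(t_1,\dots,t_n)$ with its Gauss norm. The inverse image in $X_{K'}$ of the line $(z_1,\dots,z_n)=\lambda(t_1,\dots,t_n)$ is a curve which is smooth at $x$. For small $\rho$ it contains the disc $|\lambda|\leq\rho$ around $x$, and the Gauss point of this disc projects to $x_\rho$. Subharmonicity on this curve gives
$$ (\ph-\log|s_0|)(x_\rho)\geq\ph_0. $$

Fix $\ep>0$, take $e$ and $B$ from Lemma \ref{taylor}, and choose $\rho$ so small that $-\log(B\rho)\geq e(\ph_0-2\ep)$. Proposition \ref{gauss} applies to $x_\rho$, with the system $(cs_0,s_1,\dots,s_n)$ where $|c|=\rho$. So there is a section $F$ of some $L^m$ with
$$ \log|F/s_0^m|(x_\rho)-\log\|F\|_f\geq m(\ph_0-\ep). $$
After passing to a power, $F$ is a form. We have $|F/s_0^m|(x_\rho)=|c_\alpha|\rho^{|\alpha|}$ for some $\alpha$. For this $\alpha$,
\begin{align*}
\log|c_\alpha|-\log\|F_\alpha\|_f&\geq m(\ph_0-2\ep)-|\alpha|\log(B\rho)\\
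&\geq(m+e|\alpha|)(\ph_0-2\ep).
\end{align*}
Using $F_\alpha$ in \eqref{Q}, we obtain $Q(f)\geq\ph-2\ep$ at $x$. The last assertion follows from Lemma \ref{env}.
\end{proof}

The third step needs two more lemmas. The first is a local maximum principle, which we deduce from the case of projective space. Subharmonicity along curves has an evident meaning for a metric defined only on an open set.

\begin{lem}\label{local}
Let $X\subseteq\P^N$ with $L=\cO(1)|_X$, and let $f$ be a continuous metric on $L$. Let $U\subseteq\P^{N,\an}$ be open, and let $\theta$ be a metric on $\cO(1)$ which is defined and subharmonic along curves on a neighborhood of $\ol U$. Assume that $\theta\leq f$ on $U\cap X^{\an}$ and that $\theta<Q(f)$ on $\partial U\cap X^{\an}$. Then $\theta\leq Q(f)$ on $U\cap X^{\an}$.
\end{lem}

\begin{proof}
By compactness there is a Fubini--Study metric $\psi\leq f$ with $\theta<\psi$ on $\partial U\cap X^{\an}$. Extend it to $\P^N$. The part of $\partial U$ where $\theta\geq\psi$ is compact and disjoint from $X^{\an}$. Let $G_j$ be forms of a common degree $d$ which define $X$, and replace $\psi$ by its maximum with the metrics $d^{-1}\log|G_j|+c$. This does not change $\psi$ on $X^{\an}$, and for large $c$ we get $\theta<\psi$ on $\partial U$, hence near $\partial U$.

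Let $\theta'$ be $\max(\theta,\psi)$ on $U$ and $\psi$ elsewhere. By (C1) it is subharmonic along curves, so it is psh on $\P^N$ by Proposition \ref{smooth}. Its restriction to $X$ is psh and at most $f$. Applying Lemma \ref{env} to $f+\ep$, we get $\theta'\leq Q(f)$ on $X^{\an}$.
\end{proof}

The second lemma is a form of Bauer's maximum principle \cite{Ba}.

\begin{lem}\label{peak}
Let $S$ be a non-empty compact Hausdorff space and let $\cW$ be a non-empty convex set of continuous real functions on $S$ which separates points. Then some $x\in S$ has the following property. For every open set $W\ni x$ there is $w\in\cW$ with
$$ \max_Sw-w(x)<w(x)-\max_{S\setminus W}w, $$
where the right hand side is $+\infty$ if $W=S$.
\end{lem}

\begin{proof}
Well-order $\cW$. Maximizing its members successively gives a decreasing chain of non-empty compact sets, whose intersection is a single point $x$. Let $\mu$ be a Radon probability measure with $w(x)\leq\int w\,d\mu$ for all $w\in\cW$. By transfinite induction, $\mu$ is carried by each set of the chain, so $\mu=\delta_x$.

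Suppose that $W\neq S$, and consider the compact convex set of probability measures $\mu$ with $\mu(S\setminus W)\geq1/2$. It does not contain $\delta_x$. By compactness there are $w_1,\dots,w_p\in\cW$ such that none of the vectors $(\int w_i\,d\mu-w_i(x))_i$ lies in $\R_{\geq0}^p$. A separating hyperplane yields a convex combination $w$ of the $w_i$ with $\int w\,d\mu<w(x)$ for all these $\mu$. Now take $\mu=(\delta_y+\delta_z)/2$, where $y$ and $z$ maximize $w$ on $S$ and on $S\setminus W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
We use induction on $n=\dim X$, the case $n=0$ being trivial. We may assume that $X\subseteq\P^N$ and $L=\cO(1)|_X$. Let $\ph$ be subharmonic along curves, let $f>\ph$ be continuous and put $q:=Q(f)$. By Lemma \ref{env}, we have to show that $\ph\leq q$. Replacing $\ph$ by its maximum with a Fubini--Study metric $<f$, we may assume that $\ph-f$ is bounded.

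Let $X'$ be the union of the $n$-dimensional components of $X$. Let $Z$ be the union of the other components and of the singular locus of $X$. By Proposition \ref{smooth}, $\ph\leq q$ outside $Z^{\an}$. By the induction hypothesis, $\ph|_Z$ is psh.

Suppose that the usc function $\ph-q$ has a positive maximum $M$, and let $S\subseteq Z^{\an}$ be the compact set where it is attained. On $S$, the metric $q=\ph-M$ is both upper and lower semicontinuous, hence continuous. Let $\cW$ be the set of functions $(\chi-q)|_S$, where $\chi$ runs through the convex combinations of Fubini--Study metrics on $\P^N$. It separates points, because differences of Fubini--Study metrics do. Let $x\in S$ be the point given by Lemma \ref{peak}.

\medskip\noindent
{\bf Claim.} There are an open neighborhood $W$ of $x$ in $\P^{N,\an}$ and a metric $\theta$ on $\cO(1)$, subharmonic along curves near $\ol W$, such that $\theta>q$ at $x$ and $\theta\leq q$ on $\ol W\cap(X^{\an}\setminus Z^{\an})$.

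\begin{proof}[Proof of the claim]
If $x\notin X'^{\,\an}$, take $\ol W$ disjoint from $X'^{\,\an}$ and let $\theta$ be a large Fubini--Study metric. So assume that $x\in X'^{\,\an}$.

Let $\pi$ be a linear projection to $\P^n$ whose centre is disjoint from $X$. Let $Y$ be the normalization of $\P^n$ in a finite normal extension of $K(\P^n)$ into which the function fields of all components of $X'$ embed. Let $p_1,\dots,p_r$ be all the $\P^n$-morphisms $Y\to X'$; their images cover $X'$. The group $\mathrm{Aut}(Y/\P^n)$ permutes the $p_i$, and it acts transitively on the fibres of $Y^{\an}\to\P^{n,\an}$. Hence $r^{-1}\sum_ip_i^*\ph$ is the pull-back of a metric $\Phi$ on $\cO_{\P^n}(1)$. The metric $\Phi$ is usc, since $Y^{\an}\to\P^{n,\an}$ is closed and surjective. A test curve of $\P^n$ lifts to $Y$ after a finite covering, so $\Phi$ is subharmonic along curves by (C1) and (C2).

Define a real function $h$ on $X'^{\,\an}$ by
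$$ \pi^*\Phi-q=r^{-1}(\ph-q)+h. $$
Then $p_j^*h=r^{-1}\sum_{i\neq j}(p_i^*\ph-p_j^*q)$ is usc for each $j$, and so $h$ is usc. Choose $W$ such that $\ol W$ avoids the centre of $\pi$ and $h<h(x)+M/(2r)$ on $\ol W\cap X'^{\,\an}$. Then $\theta:=\pi^*\Phi-h(x)-M/(2r)$ has the required properties.
\end{proof}

Put $\kappa:=(\theta-q)(x)>0$, and shrink $W$ so that $\theta-q\leq2\kappa$ on $\ol W\cap X^{\an}$. By Lemma \ref{peak}, we can choose $\chi$ and $\lambda>0$ such that the usc function $w:=\chi-q$ on $X^{\an}$ satisfies
$$ \max_Sw-w(x)<\lambda\kappa<w(x)-\max_{S\setminus W}w. $$
Put
$$ \omega:=\frac{\chi+\lambda\theta}{1+\lambda},\qquad R:=\omega-q,\qquad R':=\frac{w}{1+\lambda}. $$
By the claim, $R\leq R'$ on $\ol W\cap(X^{\an}\setminus Z^{\an})$. Since $R(x)=(w(x)+\lambda\kappa)/(1+\lambda)$, the choice of $\lambda$ gives a number $b<R(x)$ such that $R'<b$ on $S$ and $R<b$ on $S\cap\partial W$.

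For $0<\tau<1$ put $c:=(1-\tau)M+\tau b$. If $\tau$ is small, then
\begin{align}
(1-\tau)(\ph-q)+\tau R'&<c &&\text{on }Z^{\an},\label{i1}\\
(1-\tau)(\ph-q)+\tau R&<c &&\text{on }Z^{\an}\cap\partial W,\label{i2}\\
(1-\tau)\ph+\tau\omega-c&<f &&\text{on }Z^{\an}\cap\ol W.\label{i3}
\end{align}
Indeed, \eqref{i1} is clear on the open set $\{R'<b\}\supseteq S$. On its compact complement, $\ph-q$ is bounded by a constant smaller than $M$ and $R'$ is bounded above. The same argument gives \eqref{i2}. Finally, \eqref{i3} holds because $\ph<f$, $\omega-f$ is bounded above and $c\to M>0$ as $\tau\to0$.

Fix such a $\tau$. Since $\ph|_Z$ is psh, Dini's lemma gives a Fubini--Study metric $\psi\geq\ph$ on $Z$ for which the three inequalities hold with $\psi$ in place of $\ph$. Extend $\psi$ to $\P^N$. By upper semicontinuity, there is an open neighborhood $W'$ of $Z^{\an}$ in $\P^{N,\an}$ such that they still hold with $\ol{W'}\cap X^{\an}$ in place of $Z^{\an}$.

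We apply Lemma \ref{local} to $U:=W\cap W'$ and $\Theta:=(1-\tau)\psi+\tau\omega-c$. By \eqref{i3}, $\Theta\leq f$ on $U\cap X^{\an}$. A point of $\partial U\cap X^{\an}$ lies in $\partial W\cap\ol{W'}$ or in $\ol W\cap\partial W'$. In the first case $\Theta<q$ at this point by \eqref{i2}. In the second case the point is outside $Z^{\an}$, so $R\leq R'$ there and $\Theta<q$ by \eqref{i1}. The lemma thus gives $\Theta\leq q$ at $x$. But
$$ (\Theta-q)(x)\geq(1-\tau)M+\tau R(x)-c=\tau(R(x)-b)>0. $$
This contradiction proves the theorem.
\end{proof}

In the following consequences, $K$ and $X$ are again arbitrary.

\begin{cor}\label{cor}
A usc metric $\ph$ on $L$ is psh in each of the following cases$:$
\begin{enumerate}
\item[(1)] $X^{\an}$ is covered by open sets $U$ on each of which $\ph$ is a decreasing limit of metrics $m^{-1}\max_i(\log|s_i|+c_i)$, each given by finitely many analytic sections $s_i$ of some $L^m$ on $U$.
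\item[(2)] $\ph$ is the pointwise limit of a net of psh metrics.
\item[(3)] There is a surjective morphism $Y\to X$ of projective $K$-schemes such that the pull-back of $\ph$ is a decreasing limit of Fubini--Study metrics.
\end{enumerate}
\end{cor}

\begin{proof}
In each case $\ph$ is subharmonic along curves. For (1) this follows from (C1). For (2) it follows from the definition of subharmonicity, because $\partial D$ is finite. For (3), a test curve of $X$ lifts to $Y$ after a finite covering, and (C2) applies.
\end{proof}

\section{Proof of the second main theorem}

In this section $K$ is non-trivially valued and $\ph$ is a continuous metric on $L$. We denote the Gauss point of the projective line by $\zeta$. For a test curve $\gamma:C\to X_{K'}$, we consider the following condition.

\medskip\noindent
$(*)$ For every finite morphism $h:C\to\P^1_{K'}$, every $m\geq1$, every section $g$ of $\gamma^*L^{-m}$ on $C\setminus h^{-1}(\infty)$ and every $x\in C(K')$ with $h(x)=0$, the function $G:=m\ph+\log|g|$ satisfies
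$$ G(x)\leq\max_{y\in h^{-1}(\zeta)}G(y). $$

\medskip\noindent
The finite set $h^{-1}(\zeta)$ is the Shilov boundary of the affinoid domain $\{|h|\leq1\}$. So $(*)$ holds if $\gamma^*\ph$ is subharmonic. We first prove a converse.

\begin{lem}\label{mp}
If every test curve satisfies $(*)$, then $\ph$ is subharmonic along curves.
\end{lem}

\begin{proof}
The inequality in $(*)$ then holds at every $x\in C^{\an}$ with $|h(x)|\leq1$. Indeed, $x$ lifts to a rational point over an extension of $K'$, and subtracting the constant $h(x)$ from $h$ does not change $h^{-1}(\zeta)$.

Fix a test curve $C$ and a system $\bs$, and put $u:=\ph-\psi_{\bs}$ on $C^{\an}$. As the semistable model gets finer, $u_V$ converges uniformly to $u$. This is clear for model functions, which are dense, and the map $u\mapsto u_V$ does not increase the supremum norm. A uniform limit of subharmonic functions is subharmonic. So by (C3) it suffices to show that $\mu_{\bs}+\Delta u\geq0$ on $V$ for each model which is fine enough for $\bs$.

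Suppose that this fails at $v\in V$. Let $u'$ be obtained from $u|_V$ by lowering the value at $v$ by $\delta>0$, where $\delta$ is so small that still $\mu_{\bs}(v)+\Delta u'(v)<0$. At each point of $V\setminus\{v\}$, remove from $C^{\an}$ one open residue disc attached to that point. What remains is a strictly affinoid domain with Shilov boundary $V\setminus\{v\}$. By Fresnel--Matignon \cite{FM}, every strictly affinoid domain of $C^{\an}$ has the form $\{|h|\leq1\}$ for a non-constant rational function $h$. So there is such an $h$ with $h^{-1}(\zeta)=V\setminus\{v\}$. Replacing $h$ by $1/h$ if necessary, we may assume that $|h(v)|\leq1$.

Put $H:=h^*\cO(1)$, let $e$ be the section of $H$ with divisor $h^*(\infty)$, and put $\beta:=\max(\log|e|,\log|he|)$. The curvature of $\beta$ is supported on $V\setminus\{v\}$ and is positive at each point of this set. For large $a\in\Z$, the continuous metric
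$$ \alpha:=a\beta-\psi_{\bs}-u'_V $$
on the ample line bundle $H^a\otimes\gamma^*L^{-1}$ is therefore harmonic off $V$, with positive curvature at every point of $V$, including $v$. This remains so after any extension of the ground field, so $\alpha$ is subharmonic along curves. By Theorem \ref{main1} for $C$ and Dini's lemma, there is a Fubini--Study metric $m^{-1}\max_j(\log|g_j|+c_j)$ within $\delta/3$ of $\alpha$.

Choose $j$ for which the maximum is attained at $v$, and put $g:=g_j/e^{am}$. The function $\ph+\alpha-a\beta=u-u'_V$ equals $\delta$ at $v$ and vanishes on $h^{-1}(\zeta)$. Moreover $\beta=\log|e|$ on $\{|h|\leq1\}$. Hence $m^{-1}(m\ph+\log|g|+c_j)$ is at least $2\delta/3$ at $v$ and at most $\delta/3$ on $h^{-1}(\zeta)$. This contradicts the inequality at $v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Assume (2). By Theorem \ref{main1} and Lemma \ref{mp}, it suffices to verify $(*)$. Suppose that it fails for some $(C,\gamma,h,m,g,x)$ over $K'$, and choose $c\in\R$ with
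$$ G(x)>c>\max_{h^{-1}(\zeta)}G. $$
These data are defined over a finitely generated $K$-subalgebra $A$ of $K'$. Enlarging $A$, we obtain over $T:=\Spec A$ a smooth projective family $C_T$ of geometrically connected curves, a morphism $C_T\to X$ and a finite $T$-morphism $h:C_T\to\P^1_T$. We also obtain a section $g$ of $L^{-m}$ on $C_T^\circ:=h^{-1}(\mathbb{A}^1_T)$ and a section $x:T\to C_T$ with $h\circ x=0$. The function $G$ is now defined and continuous on $(C_T^\circ)^{\an}$, with values in $\R\cup\{-\infty\}$.

Let $t\mapsto\zeta(t)$ be the continuous section of $(\mathbb{A}^1_T)^{\an}\to T^{\an}$ given by the Gauss points of the fibres. The set $h(\{G\geq c\})$ is closed in $(\mathbb{A}^1_T)^{\an}$, because $h$ is finite. Hence
$$ \Omega:=\{t\in T^{\an}\mid G(x(t))>c,\ \ \zeta(t)\notin h(\{G\geq c\})\} $$
is open. It contains the point defined by $A\subseteq K'$. Since $K$ is non-trivially valued, the closed points of $T$ are dense in $T^{\an}$, so $\Omega$ contains a closed point $t$.

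The fibre of $C_T$ at $t$, taken over the completed algebraic closure of $K$, is then a test curve which violates $(*)$. On the other hand, its image in $X$ is a closed point or an integral closed curve. By (2), the pull-back of $\ph$ to this test curve is a uniform limit of Fubini--Study metrics. So it is subharmonic and satisfies $(*)$, which is a contradiction.
\end{proof}

\end{document}
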